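\documentclass[conference,10pt]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ex}{ex}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}

\title{Mod-$p$ L\"uck approximation for random permutation representations of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the rank of a matrix over the group algebra of a free group when the generators are replaced by independent uniform $n\times n$ permutation matrices. Over every field, we prove that the expected rank is $\rho n-O(\sqrt n)$, where $\rho$ is the inner rank of the matrix. This establishes L\"uck approximation in positive characteristic for random permutation representations of free groups. The proof applies to any system of local linear constraints joined by random matchings, and shows that its nullity equals a combinatorial lower bound up to $o(n)$. As applications, we determine the asymptotic rank over every field of the adjacency matrix of the configuration model, for any degree distribution of finite mean, and we show that optimal erasure decoding of protograph codes is governed by maximum matchings, independently of the field.
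\end{abstract}

\section{Introduction}
The L\"uck approximation problem asks whether the normalized rank of a fixed matrix over a group algebra converges along finite permutation actions that approximate the regular action. In topological terms, it asks for the linear growth rate of Betti numbers in finite covers of a fixed complex. L\"uck~\cite{luck} proved convergence over $\mathbb Q$ for residual towers of normal covers, and Jaikin-Zapirain~\cite{base} proved it for all sofic approximations in characteristic zero. These proofs use spectral measures, which are not available modulo a prime.

In positive characteristic the statement remains a conjecture; see the survey~\cite{survey}. Convergence is known for amenable groups~\cite{amenable} and in $p$-adic analytic towers~\cite{padic}. For a free group, the predicted limit is the inner rank of the matrix. This is the limit in characteristic zero~\cite{linnell}, and over any field it is approached by suitably chosen finite covers~\cite{aos}. In a different random setting, M\'esz\'aros~\cite{meszaros} showed that the normalized mod-$p$ homology of two-dimensional determinantal hypertrees vanishes in the limit.

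Here we consider the random case of the conjecture for free groups, in which the generators act by independent uniform permutations. Equivalently, we take a random lift of a fixed graph. The same matrices occur in coding theory, as the parity-check matrices of protograph codes~\cite{thorpe,mct}. To our knowledge, convergence for a general matrix was open in every positive characteristic once the group has two generators.

The closest probabilistic results concern scalar matrices with a single kind of edge. Coja-Oghlan et al.~\cite{rank} found the rank, over any field, of a sparse matrix with prescribed row and column degrees. For adjacency matrices, the real rank was studied by Bordenave, Lelarge, and Salez~\cite{diluted}. Van der Hofstad, M\"uller, and Zhu treated arbitrary fields, first for Erd\H{o}s--R\'enyi graphs~\cite{hmz1} and then for configuration models under an additional condition on the degree distribution~\cite{hmz2}. These results do not cover a general matrix over a free group algebra, in which one permutation may occur in many entries and inside longer words. On the deterministic side, Friedman~\cite{friedman} introduced the maximum excess of a sheaf on a graph. He showed that it is multiplicative under covers, and that it computes a Betti number of suitable covers after the edges are twisted by indeterminates. The approximation problem concerns the untwisted Betti number.

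Our starting point is an idea of Bar-Lev, Elishco, and Gabrys~\cite{beg}. To bound the recovery time of a symbol under optimal decoding, they append a few singleton columns, read the probability of recovery from the resulting rank increment, and integrate over the number of observations. The rank formula of~\cite{rank} is an input to their argument.

In this work, we use such increments in the opposite direction, to prove a rank formula. Forcing the variables at one site of an $(n+1)$-sheeted cover to vanish is the same as forcing a few random edge variables of an $n$-sheeted cover to vanish. The two increments therefore determine the change of nullity from $n$ to $n+1$. After a small number of singleton constraints are added, we bound this change by the normalized maximum excess and sum over $n$. This settles the random case for every free group of finite rank, every matrix, and every field. It does not settle the conjecture for arbitrary approximating sequences.

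\section{Notation and Problem Formulation}\label{sec:model}
Let $\F$ be any field, write $[n]=\{1,\ldots,n\}$, and let $\Gamma$ be the free group on $g_1,\ldots,g_r$, where $r\geq1$. A tuple $\sigma=(\sigma_1,\ldots,\sigma_r)$ of permutations of $[n]$ makes $\F^n$ a $\Gamma$-module through $g_j\bfe_i=\bfe_{\sigma_j(i)}$. Applying this representation to the entries of an $m\times k$ matrix $A$ over $\F[\Gamma]$ gives an $mn\times kn$ matrix $A(\sigma)$ over $\F$. The \emph{inner rank} $\rho(A)$ is the least $\rho$ for which $A$ is the product of an $m\times\rho$ and a $\rho\times k$ matrix over $\F[\Gamma]$. Such a factorization survives the substitution, so for every $\sigma$,
\begin{equation}\label{eq:trivial}
 \rank A(\sigma)\leq\rho(A)\,n.
\end{equation}

We work in a more general model. Fix a finite-dimensional $\F$-space $V$, a linear map $\iota:V\to V$ with $\iota^2=\mathrm{id}$, and a set of $2r$ labels $\Omega=\{h_1,\bar h_1,\ldots,h_r,\bar h_r\}$. Every label has a \emph{color}. The set of colors carries an involution, called conjugation, which may have fixed points, and $h_j$ and $\bar h_j$ have conjugate colors. A \emph{block} is a finite-dimensional space $C$ together with linear maps $f_h:C\to V$ for $h\in\Omega$.

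The elements of $[n]\times\Omega$ are called \emph{ports}, and $(i,h)$ has the color of $h$. A \emph{wiring} is a perfect matching of the ports in which each edge joins conjugate colors. A \emph{network} $G$ consists of blocks $C_1,\ldots,C_n$ and a wiring. The value of $\xi\in\bigoplus_iC_i$ at the port $p=(i,h)$ is $\xi(p)=f_h(\xi_i)$, where $f_h$ is the map belonging to block $i$. The \emph{solution space} of $G$ is
\[
 Z(G)=\{\xi:\xi(p)=\iota\xi(q)\text{ for every edge }\{p,q\}\},
\]
and its dimension $N(G)$ is the \emph{nullity} of $G$.

Let $U=(U_i)$ be a family of subspaces $U_i\subseteq C_i$. Order the two ports of each edge arbitrarily, and for $e=((i,h),(i',h'))$ put $W_e(U)=f_h(U_i)+\iota f_{h'}(U_{i'})$. Define
\begin{align*}
 \chi(U)&=\sum_i\dim U_i-\sum_e\dim W_e(U),\\
 \ex(G)&=\max_U\chi(U).
\end{align*}
These numbers do not depend on the chosen orders. The quantity $\ex(G)$ is Friedman's \emph{maximum excess}~\cite{friedman}, in dual form. Counting unknowns and equations gives $0\leq\ex(G)\leq N(G)$; see Lemma~\ref{lem:excess}.

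Finally, fix a probability distribution on a finite set of blocks. The \emph{random network} $\cG_n$ has $n$ independent blocks with this distribution and an independent uniform wiring. We write
\[
 \alpha_n=\E[N(\cG_n)],\qquad\beta_n=\E[\ex(\cG_n)].
\]
In Sections~\ref{sec:upper} and~\ref{sec:excess}, implicit constants depend only on $r$, $\dim V$, and the largest dimension of a block.

\begin{theorem}\label{thm:main}
Let $\F$ be a field, let $A$ be an $m\times k$ matrix over $\F[\Gamma]$, and let $\sigma_1,\ldots,\sigma_r$ be independent uniform permutations of $[n]$. Then
\begin{equation}\label{eq:main}
 \rho(A)\,n-c\sqrt n\leq\E[\rank A(\sigma)]\leq\rho(A)\,n,
\end{equation}
where $c$ depends only on $r$, $k$, and the largest length of a word occurring in $A$.
\end{theorem}

\begin{theorem}\label{thm:network}
For every random network model as above, $\alpha_n/n$ and $\beta_n/n$ converge to the same limit. In particular, $\E|N(\cG_n)-\ex(\cG_n)|=o(n)$.
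\end{theorem}

By~\eqref{eq:trivial} and Markov's inequality, Theorem~\ref{thm:main} gives $\rank A(\sigma)/n\to\rho(A)$ in probability. For $r\geq2$, the action is transitive with probability tending to one, and a point stabilizer is then a uniform subgroup of index $n$. Hence, the approximation holds for almost all subgroups of index $n$. Also, if $X$ is a finite complex with a homomorphism $\pi_1(X)\to\Gamma$, then the boundary maps of the cover defined by $\sigma$ have the form $A(\sigma)$. Its Betti numbers over $\F$, divided by $n$, therefore converge in probability to integers.

Both theorems rest on one inequality, proved in Section~\ref{sec:upper}, that bounds $\alpha_n$ in terms of $\beta_1,\ldots,\beta_n$. Section~\ref{sec:excess} analyzes the maximum excess and completes the two proofs. Section~\ref{sec:applications} gives the applications.

\section{An Upper Bound on the Expected Nullity}\label{sec:upper}
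The aim of this section is the following estimate.

\begin{proposition}\label{prop:upper}
For every $n\geq1$,
\begin{equation}\label{eq:upper}
 \alpha_n\leq\sum_{\ell=1}^{n}\frac{\beta_\ell}{\ell}+O(\sqrt n).
\end{equation}
\end{proposition}

We compare systems of consecutive sizes, as in the scheme of Aizenman, Sims, and Starr~\cite{ass}, which was applied to ranks in~\cite{rank}. Instead of deriving a variational formula for the increment, we bound it by the excess of a family of subspaces taken from the network itself.

Let $Z$ be a subspace of $Z(G)$. Denote its image in $C_i$ by $Z_i$. For a set $Q$ of ports, let $Z_Q$ be the image of $Z$ under $\xi\mapsto(\xi(p))_{p\in Q}$, and let $Z[Q]$ be the kernel of this map. Passing from $Z$ to $Z[Q]$ is called \emph{pinning} $Q$. It corresponds to appending singleton columns in~\cite{beg}, and its cost is
\begin{equation}\label{eq:cost}
 \dim Z-\dim Z[Q]=\dim Z_Q.
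\end{equation}
A solution vanishes at one port of an edge if and only if it vanishes at the other. Thus, $\dim Z_e=\dim Z_{\{p\}}$ for every edge $e$ and every $p\in e$.

\begin{lemma}\label{lem:excess}
Let $G$ be a network.
\begin{enumerate}
\item[(i)] Let $\F'$ be a field containing $\F$, and choose a nonzero $t_e\in\F'$ for each edge $e=(p,q)$. The solutions $\xi\in\bigoplus_iC_i\otimes\F'$ of the equations $\xi(p)=t_e\iota\xi(q)$ form a space of dimension at least $\ex(G)$. In particular, $N(G)\geq\ex(G)$.
\item[(ii)] Every subspace $Z\subseteq Z(G)$ satisfies
\[
 \sum_i\dim Z_i-\sum_e\dim Z_e\leq\ex(G).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\xi\mapsto(\xi(p)-t_e\iota\xi(q))_e$ sends $\bigoplus_iU_i\otimes\F'$ into $\bigoplus_eW_e(U)\otimes\F'$, so its kernel has dimension at least $\chi(U)$. This proves (i). For (ii), take $U_i=Z_i$. For an edge $e=(p,q)$, both summands of $W_e(U)$ equal $Z_{\{p\}}$. Hence, the left side in (ii) is $\chi(U)$.
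\end{proof}

The expression in (ii) is the linear form of the Bethe entropy, and is analogous to the functional in Bowen's $f$-invariant~\cite{bowen}.

Next, let $G$ be a network with $n+1$ blocks. We define a network $G^-$ on its first $n$ blocks. Let $Q$ be the set of ports of these blocks that are matched to ports of block $n+1$. Add to the wiring the $r$ auxiliary edges $\{(n+1,h_j),(n+1,\bar h_j)\}$. The ports of $Q$ are then the ends of disjoint paths through block $n+1$. Replace each path by an edge joining its ends, and discard block $n+1$. Each path has an odd number of edges, and each edge joins conjugate colors, so the result is a wiring.

\begin{lemma}\label{lem:identity}
Let $\Pi$ be a set of ports of the first $n$ blocks, and put $Y=Z(G)[\Pi]$ and $Z=Z(G^-)[\Pi]$. Then
\begin{equation}\label{eq:identity}
 \dim Y-\dim Z=\dim Y_{n+1}-\dim Z_Q.
\end{equation}
\end{lemma}
\begin{proof}
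Consider the vectors $(\xi_1,\ldots,\xi_n)$ that vanish on $\Pi\cup Q$ and satisfy the equations of all edges of $G$ that avoid block $n+1$. Extended by $\xi_{n+1}=0$, they form the kernel of the projection $Y\to C_{n+1}$, which has dimension $\dim Y-\dim Y_{n+1}$. They also form $Z[Q]$, since the remaining edges of $G^-$ join ports of $Q$. Now apply~\eqref{eq:cost}.
\end{proof}

A \emph{probe} on $n$ blocks is a sequence $P=(p_1,\ldots,p_r)$ of independent ports, where $p_j$ is uniform among the ports that have the color of $h_j$. Probes are drawn independently of the network, and we also regard them as sets. Let $\overline P$ be the union of the edges that meet $P$. The next lemma says that $Q$ behaves like $\overline P$. Its proof is given in Appendix~\ref{app:upper}.

\begin{lemma}\label{lem:law}
The network $\cG_{n+1}^-$ has the distribution of $\cG_n$. The total variation distance between the distributions of $(\cG_{n+1}^-,Q)$ and $(\cG_n,\overline P)$ is $O(1/n)$.
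\end{lemma}

To use~\eqref{eq:identity}, we need the values at the ports of a probe to be nearly independent. This holds after a random number of other probes have been pinned. The argument is a linear version of the pinning lemma of Montanari~\cite{montanari}; see also~\cite{rank}.

\begin{lemma}\label{lem:pin}
Let $G$ be a network with $n$ blocks, and let $S\geq1$ be an integer. Choose $\theta$ uniformly in $\{0,\ldots,S-1\}$, let $\Pi$ be the union of $\theta$ independent probes, and put $Z=Z(G)[\Pi]$. For a further independent probe $P$,
\begin{equation}\label{eq:pin}
 \E[\dim Z_P]\geq\frac1n\,\E\Bigl[\sum_e\dim Z_e\Bigr]-\frac{r\dim V}{S}.
\end{equation}
\end{lemma}
\begin{proof}
Let $Z^s$ be the space obtained by pinning $s$ independent probes, and put $\gamma_j(s)=\E[\dim Z^s_{\{p_j\}}]$. Pinning $p_1,\ldots,p_r$ one at a time and using~\eqref{eq:cost} gives
\[
 \dim Z^s_P=\sum_{j=1}^r\dim\bigl(Z^s[\{p_1,\ldots,p_{j-1}\}]\bigr)_{\{p_j\}}.
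\]
In the $j$-th term, complete $p_1,\ldots,p_{j-1}$ to a probe with fresh ports, independent of $p_j$. Pinning these ports as well can only decrease the term, so its expectation is at least $\gamma_j(s+1)$. Since $0\leq\gamma_j\leq\dim V$, averaging over $s$ gives
\begin{align*}
 \E[\dim Z_P]&\geq\sum_{j=1}^r\frac1S\sum_{s=0}^{S-1}\gamma_j(s+1)\\
 &\geq\sum_{j=1}^r\E[\dim Z_{\{p_j\}}]-\frac{r\dim V}{S}.
\end{align*}
If exactly $a$ of the pairs $\{h_j,\bar h_j\}$ carry a given unordered pair of colors, then $G$ has $an$ edges with these colors. For each of the $a$ corresponding indices $j$, the edge through $p_j$ is uniform among them. The last sum therefore equals $\frac1n\E[\sum_e\dim Z_e]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $n\geq2$, $n_0=\lfloor n/2\rfloor$, and $S=\lceil\sqrt n\rceil$, and choose $\theta$ as in Lemma~\ref{lem:pin}. For $n_0\leq\ell\leq n$, let $\Pi_\ell$ be the union of $\theta$ independent probes on $\ell$ blocks, and put $Z^{(\ell)}=Z(\cG_\ell)[\Pi_\ell]$. Define $\Phi_\ell=\E[\dim Z^{(\ell)}]$ and
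\[
 u_\ell=\frac1\ell\,\E\Bigl[\sum_i\dim Z^{(\ell)}_i\Bigr],\quad
 w_\ell=\frac1\ell\,\E\Bigl[\sum_e\dim Z^{(\ell)}_e\Bigr].
\]
Both $u_\ell$ and $w_\ell$ are $O(1)$. By~\eqref{eq:cost} and Lemma~\ref{lem:excess}(ii),
\begin{equation}\label{eq:two}
 |\Phi_\ell-\alpha_\ell|=O(S),\qquad u_\ell-w_\ell\leq\frac{\beta_\ell}{\ell}.
\end{equation}

Fix $n_0\leq\ell<n$. By Lemma~\ref{lem:law}, we may take $\cG_\ell=\cG_{\ell+1}^-$. We obtain $\Pi_\ell$ from $\Pi_{\ell+1}$ by redrawing every sampled port that lies in block $\ell+1$, uniformly among the ports of its color in the first $\ell$ blocks. The expected number of redrawn ports is at most $rS/(\ell+1)$.

Put $Y=Z(\cG_{\ell+1})[\Pi_\ell]$. Each redrawn port changes the dimension by at most $\dim V$, and $Y=Z^{(\ell+1)}$ if none is redrawn. Since the blocks of $\cG_{\ell+1}$ are exchangeable, it follows that
\begin{align*}
 \E[\dim Y]&=\Phi_{\ell+1}+O(S/\ell),\\
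 \E[\dim Y_{\ell+1}]&=u_{\ell+1}+O(S/\ell).
\end{align*}
The quantity $\dim Z^{(\ell)}_Q$ is bounded, and $\Pi_\ell$ is independent of $\cG_{\ell+1}$. Moreover, $\dim Z^{(\ell)}_{\overline P}=\dim Z^{(\ell)}_P$. Hence, Lemmas~\ref{lem:law} and~\ref{lem:pin} give
\[
 \E[\dim Z^{(\ell)}_Q]\geq w_\ell-O(1/\ell+1/S).
\]
Taking expectations in~\eqref{eq:identity}, we obtain
\[
 \Phi_{\ell+1}-\Phi_\ell\leq u_{\ell+1}-w_\ell+O(1/\sqrt n).
\]
Summing over $n_0\leq\ell<n$ gives
\[
 \Phi_n-\Phi_{n_0}\leq\sum_{\ell=n_0+1}^{n}(u_\ell-w_\ell)+w_n-w_{n_0}+O(\sqrt n),
\]
and therefore, by~\eqref{eq:two},
\[
 \alpha_n-\alpha_{n_0}\leq\sum_{\ell=n_0+1}^{n}\frac{\beta_\ell}{\ell}+O(\sqrt n).
\]
Apply this inequality to $n,\lfloor n/2\rfloor,\lfloor n/4\rfloor,\ldots$ and add the results. The errors sum to $O(\sqrt n)$. Since $\alpha_1=O(1)$ and $\beta_1\geq0$, this proves~\eqref{eq:upper}.
\end{proof}

\section{The Maximum Excess}\label{sec:excess}
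It remains to control the sum in~\eqref{eq:upper}. For permutation representations, all of its terms are equal. For general networks, the inequality itself forces the terms to converge.

Suppose first that $\iota=\mathrm{id}$, that the $2r$ labels have distinct colors, and that all blocks equal one block $C$. The networks are then indexed by tuples $\sigma$, where $G(\sigma)$ has the edges $\{(i,h_j),(\sigma_j(i),\bar h_j)\}$. A uniform wiring corresponds to independent uniform permutations. Let
\[
 \delta=\max_{U\subseteq C}\Bigl(\dim U-\sum_{j=1}^r\dim\bigl(f_{h_j}(U)+f_{\bar h_j}(U)\bigr)\Bigr),
\]
where $U$ ranges over subspaces. The next lemma and its proof are due to Friedman~\cite{friedman}. We include the argument in our notation.

\begin{lemma}\label{lem:cover}
For every tuple $\sigma$ of permutations of $[n]$, we have $\ex(G(\sigma))=n\delta$.
\end{lemma}
\begin{proof}
Constant families give $\ex(G(\sigma))\geq n\delta$. For the converse, note that in any network $W_e(U+U')=W_e(U)+W_e(U')$ and $W_e(U\cap U')\subseteq W_e(U)\cap W_e(U')$, where sums and intersections are taken block by block. Hence,
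\[
 \chi(U+U')+\chi(U\cap U')\geq\chi(U)+\chi(U').
\]
A sum of maximizers is thus a maximizer, so there is a unique largest maximizer.

Let $\Lambda$ be the finite group generated by $\sigma_1,\ldots,\sigma_r$. Let $\widehat G$ be the network whose blocks are indexed by $\Lambda$, with $\sigma_j$ acting by left multiplication. Right multiplications are automorphisms of $\widehat G$ and act transitively on its blocks. The largest maximizer is invariant under them, so it is constant, and $\ex(\widehat G)=|\Lambda|\delta$.

Given a family $U$ on $G(\sigma)$ and $i\in[n]$, define a family on $\widehat G$ by $U^i_\tau=U_{\tau(i)}$ for $\tau\in\Lambda$. Since every $\tau$ permutes $[n]$,
\[
 |\Lambda|\,\chi(U)=\sum_{i=1}^n\chi(U^i)\leq n|\Lambda|\delta.\qedhere
\]
\end{proof}

We use one result from ring theory, only to identify the limit. It follows from the fact that $\F[\Gamma]$ is a free ideal ring, with $\cD$ its universal field of fractions.

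\begin{theorem}[{\cite[Chapter~7]{cohn}}]\label{thm:cohn}
The algebra $\F[\Gamma]$ embeds in a division $\F$-algebra $\cD$ such that every matrix $A$ over $\F[\Gamma]$ has rank $\rho(A)$ over $\cD$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first linearize $A$ in the standard way, with one unknown for each word. Write $A=\sum_{w\in B}A_ww$, where $A_w\in\F^{m\times k}$ and $B$ is the smallest ball about the identity of $\Gamma$ that contains all words occurring in $A$. Let $V=(\F^k)^B$ and
\[
 C=\Bigl\{x\in V:\sum_{w\in B}A_wx_w=0\Bigr\}.
\]
If $g_jw\in B$, put $f_{h_j}(x)_w=x_w$ and $f_{\bar h_j}(x)_w=x_{g_jw}$. Otherwise, let both components be zero.

Let $L$ be a left $\F[\Gamma]$-module. Then $C\otimes_\F L$ consists of the families $(x_w)_{w\in B}$ in $L^k$ with $\sum_wA_wx_w=0$. The equations
\begin{equation}\label{eq:module}
 (f_{\bar h_j}\otimes1)\xi=(f_{h_j}\otimes g_j)\xi,\qquad j\in[r],
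\end{equation}
state that $x_{g_jw}=g_jx_w$ whenever $w,g_jw\in B$. Since $B$ is connected in the Cayley graph, they are equivalent to $x_w=wx_1$ for all $w\in B$. Thus, $\xi\mapsto x_1$ identifies the solutions of~\eqref{eq:module} in $C\otimes L$ with the kernel of $A$ on $L^k$.

For $L=\F^n$, write $\xi=\sum_i\xi_i\otimes\bfe_i$. Then~\eqref{eq:module} becomes $f_{\bar h_j}(\xi_{\sigma_j(i)})=f_{h_j}(\xi_i)$, which are the equations of $G(\sigma)$. Hence, $N(G(\sigma))=kn-\rank A(\sigma)$. By Lemma~\ref{lem:cover}, $\beta_\ell=\ell\delta$ for every $\ell$, and Proposition~\ref{prop:upper} gives
\begin{equation}\label{eq:delta}
 \E[\rank A(\sigma)]\geq(k-\delta)n-O(\sqrt n).
\end{equation}
The implicit constant depends only on $r$ and $\dim V=k|B|$.

Now take $L=\cD$, and let $U\subseteq C$ attain $\delta$. The differences of the two sides of~\eqref{eq:module} define a right $\cD$-linear map
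\[
 U\otimes\cD\longrightarrow\bigoplus_{j=1}^r\bigl(f_{h_j}(U)+f_{\bar h_j}(U)\bigr)\otimes\cD.
\]
Its kernel has dimension at least $\delta$ over $\cD$, and it embeds in the kernel of $A$ on $\cD^k$. By Theorem~\ref{thm:cohn}, the latter has dimension $k-\rho(A)$. Hence, $k-\delta\geq\rho(A)$, and~\eqref{eq:delta} and~\eqref{eq:trivial} prove~\eqref{eq:main}.
\end{proof}

Comparing~\eqref{eq:delta} with~\eqref{eq:trivial} also gives $\rho(A)=k-\delta$. This is the analogue for $\F[\Gamma]$ of the formula of Fortin and Reutenauer~\cite{fr} for noncommutative rank.

\begin{proof}[Proof of Theorem~\ref{thm:network}]
Put $y_n=\beta_n/n$ and $s_n=\frac1n\sum_{\ell\leq n}y_\ell$. These sequences are nonnegative and bounded. By Lemma~\ref{lem:excess}(i) and Proposition~\ref{prop:upper}, there is a constant $c$ such that
\begin{equation}\label{eq:sandwich}
 y_n\leq\frac{\alpha_n}{n}\leq s_n+\frac{c}{\sqrt n}.
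\end{equation}
Consequently, for $n\geq2$,
\[
 s_n-s_{n-1}=\frac{y_n-s_n}{n-1}\leq\frac{c}{(n-1)\sqrt n}.
\]
The right side is summable and $s_n\geq0$, so $s_n$ converges to a limit $s$.

The networks $G$ and $G^-$ differ in one block and at most $3r$ edges, so $|\ex(G)-\ex(G^-)|=O(1)$. By Lemma~\ref{lem:law}, $|\beta_{n+1}-\beta_n|=O(1)$, and thus $|y_{n+1}-y_n|=O(1/n)$. Fix $\eta>0$. Since $s_n\to s$, the average of $y_\ell$ over $n<\ell\leq(1+\eta)n$ tends to $s$. This average differs from $y_n$ by $O(\eta)$. Letting $\eta\downarrow0$ gives $y_n\to s$, and~\eqref{eq:sandwich} gives $\alpha_n/n\to s$.
\end{proof}

\section{Structured Graph and Code Ensembles}\label{sec:applications}
For matrices with scalar entries, Theorem~\ref{thm:network} expresses the rank through the size $\nu$ of a maximum matching. We prove this for random graphs with any finite number of vertex and edge types, and then specialize it to prescribed degrees and to codes.

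\subsection{Rank and matching number}
Fix a finite set $T$. Assign to every label $h\in\Omega$ an element of $T$ and a nonzero weight $\lambda_h\in\F$. If $h$ is assigned to $t$, we regard the port $(i,h)$ as a half-edge at the vertex $(i,t)$. A uniform wiring then defines a random multigraph on $[n]\times T$. Retain each vertex $(i,t)$ independently, with a probability that depends only on $t$, and let $X_n$ be the multigraph induced on the retained vertices.

The \emph{weighted adjacency matrix} $M_n$ of $X_n$ is defined as follows. An edge that joins a port with label $h$ at $v$ to a port with label $h'$ at $v'$ adds $\lambda_h$ to the entry $(v,v')$ and $\lambda_{h'}$ to the entry $(v',v)$. The matrix need not be symmetric.

Order the ports of each edge $e$, and multiply its two contributions by $t_e$ and $t_e^{-1}$, respectively, where the $t_e$ are independent indeterminates. Call the resulting matrix $\widetilde M_n$. The following deterministic fact is proved in Appendix~\ref{app:applications}, by a variant of the usual argument for the Tutte matrix.

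\begin{lemma}\label{lem:twist}
Over the field of rational functions in the $t_e$, we have $\rank\widetilde M_n\geq2\nu(X_n)$.
\end{lemma}

\begin{proposition}\label{prop:matching}
For every field and every choice of nonzero weights, $\E[\rank M_n]/n$ converges, and
\begin{equation}\label{eq:matching}
 \E\bigl|\rank M_n-2\nu(X_n)\bigr|=o(n).
\end{equation}
\end{proposition}
\begin{proof}
Let $V=\F^2$, and let $\iota$ exchange the two coordinates. A block has an unknown $x_v$ for each of its vertices and an unknown $y_h$ for each label. At a retained vertex $v$ we impose $\sum_h\lambda_hy_h=0$, summed over the labels at $v$. At any other vertex we impose $x_v=0$. For a label $h$ at $v$, let $f_h=(x_v,y_h)$.

The edge equations say that $y_h$ equals the value of $x$ at the other end of the edge. Hence, $Z(\cG_n)\cong\ker M_n$, and $\E[\rank M_n]/n$ converges by Theorem~\ref{thm:network}. In the same way, the solutions of the twisted equations in Lemma~\ref{lem:excess}(i) form the kernel of $\widetilde M_n$. If $X_n$ has $n'$ vertices, Lemma~\ref{lem:twist} therefore gives $\ex(\cG_n)\leq n'-2\nu(X_n)$. Since $N(\cG_n)=n'-\rank M_n$,
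\[
 2\nu(X_n)-\rank M_n\leq N(\cG_n)-\ex(\cG_n).
\]
The right side is nonnegative and has expectation $o(n)$.

For the other direction, a largest nonzero minor gives $\rank M_n$ nonzero entries, no two in the same row or column. Viewed as arcs, they form vertex-disjoint directed paths and cycles. A path or an even cycle with $a$ arcs contains a matching of size at least $a/2$, and an odd cycle contains one of size $(a-1)/2$. Thus, $\rank M_n-2\nu(X_n)$ is at most the largest number of vertex-disjoint cycles in $X_n$, including loops.

For fixed $a$, there are $O(n^a)$ possible cycles of length $a$, and each is present with probability $O(n^{-a})$. Also, at most $n|T|/a$ vertex-disjoint cycles have length greater than $a$. Letting $n\to\infty$ and then $a\to\infty$ proves~\eqref{eq:matching}.
\end{proof}

\subsection{Graphs with prescribed degrees}
Consider degree sequences on $n$ vertices whose empirical distributions converge to a distribution $\pi$, and whose means converge to the mean of $\pi$. Assume that this mean is finite and positive, and put $\varphi(z)=\sum_d\pi_dz^d$. The \emph{configuration model} pairs the half-edges uniformly at random. Its adjacency matrix counts edges with multiplicity and counts each loop twice.

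This model converges locally in probability to the unimodular Galton--Watson tree with degree distribution $\pi$~\cite[Chapter~4]{hofstad}. For graph sequences with this local limit, Bordenave, Lelarge, and Salez~\cite{matchings} proved that $2\nu/n\to1-\max_{0\leq z\leq1}F(z)$, where
\[
 F(z)=z\varphi'(1-z)+\varphi(1-z)+\varphi\Bigl(1-\frac{\varphi'(1-z)}{\varphi'(1)}\Bigr)-1.
\]

\begin{corollary}\label{cor:degrees}
Over every field, the rank of the adjacency matrix of the configuration model, divided by $n$, converges in probability to $1-\max_{0\leq z\leq1}F(z)$.
\end{corollary}

The proof, given in Appendix~\ref{app:applications}, approximates the degree sequence by copies of one block. The results of~\cite{hmz2} allow more general edge weights, whereas Corollary~\ref{cor:degrees} needs no condition on $\pi$ beyond a finite mean.

\subsection{Optimal erasure decoding}
Suppose that $T$ is divided into $k\geq1$ variable vertices and some check vertices, and that the colors force every edge to join a variable to a check. With all vertices retained, let $H_n$ be the submatrix of $M_n$ with check rows and variable columns. The codes $\ker H_n$ include the multi-edge-type ensembles with rational proportions~\cite{mct}. Giving each edge of a base graph its own pair of colors yields the protograph ensembles~\cite{thorpe}.

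Erase each variable independently with probability $\varepsilon\in(0,1)$. Let $I$ be the erased set, and let $\nu_I$ be the matching number of the graph induced on $I$ and the checks. Let $P_n(\varepsilon)$ be the probability that a uniformly chosen variable, given that it is erased, is not determined by the unerased symbols.

\begin{corollary}\label{cor:erasure}
The limit
\[
 \psi(\varepsilon)=\lim_{n\to\infty}\frac{\E[|I|-\nu_I]}{kn}
\]
exists and is convex. For every field and every choice of nonzero weights, $P_n(\varepsilon)\to\psi'(\varepsilon)$ wherever $\psi$ is differentiable, and hence for all but countably many $\varepsilon$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:matching}, retaining the checks and the erased variables. The matrix $M_n$ then consists of two off-diagonal blocks, one of which is the submatrix $H_{n,I}$ formed by the erased columns. Each block has rank at most $\nu_I$. Hence,~\eqref{eq:matching} gives $\E[\nu_I-\rank H_{n,I}]=o(n)$. It follows that the limit exists and that $\psi_n(\varepsilon)=\E[\dim\ker H_{n,I}]/(kn)$ converges to it.

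Adding a variable to $I$ raises the nullity by one if its column lies in the span of the other erased columns, and leaves it unchanged otherwise. The first case occurs exactly when the variable cannot be recovered. Thus, $\psi_n'=P_n$, which is the area theorem for the erasure channel~\cite{maxwell}. Since $P_n$ is nondecreasing, $\psi_n$ is convex. The derivatives of pointwise convergent convex functions converge wherever the limit is differentiable.
\end{proof}

\section{Conclusion}
We proved that a matrix over a free group algebra, evaluated at independent uniform permutations, has expected rank within $O(\sqrt n)$ of $n$ times its inner rank, over every field. For general random linear networks, the nullity and the maximum excess differ by $o(n)$ in expectation. For sparse scalar matrices with finitely many types, this reduces the rank to a matching number.

The proof needs random wiring, through Lemma~\ref{lem:law}, and says nothing about an arbitrary sequence of covers of growing girth. We also do not know the best error term in Theorem~\ref{thm:main}. It cannot be smaller than order $\log n$, since for $A=1-g_1$ the nullity is the number of cycles of $\sigma_1$.

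\section*{AI Statement}
This paper, including its proofs, was written by Claude, an AI model developed by Anthropic. It has not been checked by a human referee.

\appendices

\section{Proofs for Section~\ref{sec:upper}}\label{app:upper}
\begin{proof}[Proof of Lemma~\ref{lem:law}]
The blocks are independent of the wiring, so it suffices to consider wirings. The color-preserving permutations of the ports of the first $n$ blocks act transitively on the wirings of $n$ blocks. They also preserve the uniform distribution on the wirings of $n+1$ blocks, and they commute with $G\mapsto G^-$. The wiring of $\cG_{n+1}^-$ is therefore uniform.

Let $\mathcal E$ be the event that no edge joins two ports of block $n+1$. Every color in use occurs on at least $n+1$ ports, so $\mathcal E$ has probability $1-O(1/n)$. On $\mathcal E$, let $p_j$ be the port matched to $(n+1,\bar h_j)$. It has the color of $h_j$. The ports $p_1,\ldots,p_r$ lie on distinct edges of $G^-$, and the union of these edges is $Q$.

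Conversely, take a wiring of $n$ blocks and ports $p_1,\ldots,p_r$ of these colors on distinct edges $\{p_j,q_j\}$. They arise from exactly one wiring in $\mathcal E$, obtained by matching $p_j$ to $(n+1,\bar h_j)$ and $q_j$ to $(n+1,h_j)$. Hence, conditioned on $\mathcal E$, the wiring of $\cG_{n+1}^-$ together with $(p_1,\ldots,p_r)$ is distributed as a uniform wiring together with a probe, conditioned on the probe meeting $r$ distinct edges. The latter event also has probability $1-O(1/n)$, which proves the lemma.
\end{proof}

\section{Proofs for Section~\ref{sec:applications}}\label{app:applications}
\begin{proof}[Proof of Lemma~\ref{lem:twist}]
Let $J$ be the vertex set of a maximum matching. We show that the principal minor of $\widetilde M_n$ on $J$ is nonzero. Its expansion has one term for each \emph{selection}, that is, each choice of one port at every $v\in J$ such that sending $v$ to the other end of the chosen edge is a permutation of $J$. The matching provides at least one selection.

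Call an edge \emph{single} if exactly one of its ports is chosen, and \emph{double} if both are. The term of a selection is a nonzero scalar times $\prod t_e^{\pm1}$, where the product is over the single edges and each exponent records which port is chosen. This monomial therefore determines the chosen ports on single edges. The double edges form a perfect matching of the set $J'$ of remaining vertices.

Take a selection with as many single edges as possible. If another selection had the same monomial, then $J'$ would have two distinct perfect matchings. Their symmetric difference would contain an alternating cycle, possibly formed by two parallel edges. Choosing the ports along this cycle in one direction, and keeping all other choices, would give a selection with more single edges. This is impossible. The monomial thus occurs in exactly one term, and the minor is nonzero.
\end{proof}

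\begin{proof}[Proof of Corollary~\ref{cor:degrees}]
Let $\mu=\varphi'(1)$ and fix $0<\eta<\mu$. Choose a positive integer $L$ and even integers $L_d\geq0$, only finitely many of them nonzero, such that $L_d/L<\pi_d$ whenever $L_d>0$, and $\sum_ddL_d/L>\mu-\eta$. Let $T$ consist of $L_d$ vertices of degree $d$ for each $d$. Give all labels one self-conjugate color and weight one, and retain all vertices.

For large $n$, the degree sequence contains $\lfloor n/L\rfloor$ disjoint copies of $T$. The other vertices carry an even number of half-edges, and this number is at most $2\eta n$. Pair these half-edges by fixed auxiliary edges and contract the resulting paths, as in the definition of $G^-$. By the symmetry argument in the proof of Lemma~\ref{lem:law}, this produces a uniform pairing on the copies of $T$, which is the model $X_{\lfloor n/L\rfloor}$.

Apart from isolated vertices, the two graphs differ in $O(\eta n)$ edges, with an absolute implicit constant. Adding or deleting an edge changes the rank by at most two and the matching number by at most one. By Proposition~\ref{prop:matching}, the adjacency matrix $M$ of the configuration model therefore satisfies
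\[
 \limsup_{n\to\infty}\frac1n\,\E|\rank M-2\nu|=O(\eta).
\]
Letting $\eta\downarrow0$ and using the limit of $2\nu/n$ from~\cite{matchings} completes the proof.
\end{proof}

\end{document}
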